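\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\den}{\mathcal{D}}
\newcommand{\rare}{\mathcal{R}}
\newcommand{\nb}{\mathcal{N}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{spec}{Spectral control}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lifshitz tails in a constant magnetic field]
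{Lifshitz tails in a constant magnetic field in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Schr\"odinger operator with a constant magnetic field and a repulsive random
potential of short range is considered in any dimension. The logarithmic
asymptotics of the integrated density of states at the bottom of the spectrum is
determined, including the constant. For Poissonian impurities in three dimensions,
this proves the formula proposed by Leschke and Warzel. For planar alloy-type
potentials, the constant is obtained at every Landau level.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the random Schr\"odinger operator
\begin{equation}
 H=\frac12(-i\nabla-A)^2+V,\qquad V(x)=\int_{\R^d}u(x-x')\,\mu(dx'),
\end{equation}
where $A$ generates a nonzero constant magnetic field, $u\ge0$ is a single site
potential, and $\mu$ is a random measure describing the impurities. After a
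rotation and a change of gauge, we may write $d=2k+m$ with $k\ge1$, $m\ge0$, and
$x=(z,y)\in\C^k\times\R^m$ with $z_j=x_{2j-1}+ix_{2j}$, so that
\[
 A(x)=\sum_{j=1}^k\frac{b_j}{2}\,(x_{2j-1}e_{2j}-x_{2j}e_{2j-1}),\qquad b_j>0 .
\]
Without the potential, the spectrum starts at $E_0=\sum_jb_j/2$. Three-dimensional
space corresponds to $k=m=1$, with $y$ the coordinate along the field. We write
$b=b_1$ when $k=1$.

Let $n_L(\lambda)$ be the number of eigenvalues not exceeding $\lambda$ of $H$ in
$\Lambda_L=(0,L)^d$, $L\in\N$, with the Dirichlet boundary condition. The integrated
density of states is
\begin{equation}\label{ids}
 N(\lambda)=\lim_{L\to\infty}L^{-d}\,\E[n_L(\lambda)]
 =\sup_{L}L^{-d}\,\E[n_L(\lambda)].
\end{equation}
Under the assumptions below, the limit exists and equals the supremum by Dirichlet
bracketing and covariance under magnetic translations. We study the decay of
$N(E_0+E)$ as $E\downarrow0$, known as the Lifshitz tail. The answer is given in
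Theorem~\ref{main}. Section~\ref{further} treats the higher Landau levels and the
averaged heat kernel.

In the absence of a field, the tail for Poissonian impurities of short range is
the probability of finding an empty ball with principal eigenvalue $E$, on the
logarithmic scale. This is due to Donsker and Varadhan \cite{DV75} and Nakao
\cite{Nak77}; see also \cite{Szn98}. The magnetic counterpart of this theorem has
been known in two dimensions only.

\subsection{Basic assumptions}
We assume the following throughout.

(i) The function $u$ is bounded, measurable and nonnegative, and
\begin{equation}\label{decay}
 \lim_{|x|\to\infty}|x|^{-2}\log u(x)=-1/\sigma^2
\end{equation}
for some $\sigma\in[0,\infty)$. If $\sigma=0$, the right hand side is $-\infty$,
which includes compactly supported $u$. The infimum of $u$ is positive on some ball
centered at the origin, and on every ball if $\sigma>0$.

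(ii) The restrictions of $\mu(\gamma+\cdot)$ to $[0,1)^d$, $\gamma\in\Z^d$, are
independent and identically distributed. Their masses
$M_\gamma=\mu(\gamma+[0,1)^d)$ have a finite mean, and
\begin{equation}\label{mass}
 \lim_{t\to\infty}t^{-\beta}\log\P(M_0\le e^{-t})=-\kappa
\end{equation}
for some $\beta\ge0$ and $\kappa\in(0,\infty)$.

Then $V$ is almost surely locally bounded. The main example is the Poisson point
process of intensity $\nu$, for which $\beta=0$ and $\kappa=\nu$. Alloy-type
potentials, where $\mu=\sum_\gamma M_\gamma\delta_\gamma$, are also covered. They
have $\beta=0$ if $0<\P(M_0=0)<1$, and $\beta=1$ if $\P(M_0\le t)=t^{\kappa+o(1)}$
as $t\downarrow0$.

\subsection{Motivation}
In the plane, the Poissonian problem was solved in \cite{BHKL95,HLW99} for $u$
decaying more slowly than a Gaussian. The harder cases of compact support and of
Gaussian decay were settled by Erd\H{o}s, under conditions on $u$ of the type (i).
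Here and below, $f\sim g$ means $f/g\to1$.

\begin{thm}[\cite{Erd98,Erd01}]\label{erdos}
Let $d=2$ and let $\mu$ be the Poisson point process of intensity $\nu$. Then
\[
 \log N(E_0+E)\sim-\nu\pi\Bigl(\frac2b+\sigma^2\Bigr)|\log E|
 \quad\text{as }E\downarrow0.
\]
\end{thm}

The optimal configuration is thus an empty disc of area $\pi(2/b+\sigma^2)|\log E|$.
The proof relies on an isoperimetric inequality for the planar magnetic Laplacian
\cite{Erd96}.

In three dimensions, slowly decaying $u$ were treated by Hundertmark, Kirsch and
Warzel \cite{HKW03}, and further bounds are in Warzel's thesis \cite{War01}. For $u$
of short range, Leschke and Warzel \cite{LW04} proposed that the optimal
configuration is an empty cylinder parallel to the field. Its cross section is the
disc above, and its length $\pi/\sqrt{2E}$ is that of an interval with principal
eigenvalue $E$. The resulting prediction is
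\begin{equation}\label{LW}
 \log N(E_0+E)\sim-\nu\pi\Bigl(\frac2b+\sigma^2\Bigr)|\log E|\;\frac{\pi}{\sqrt{2E}} .
\end{equation}
The lower bound follows from a trial function. To the best of our knowledge, the
matching upper bound has remained open.

For alloy-type potentials, the sharp form of the tail has been missing even in the
plane. Klopp and Raikov \cite{KR06} and Klopp \cite{Klo10} showed that for $\beta=1$
the tail at a Landau level is of the type $\exp(-|\log E|^2)$, without identifying
the constant. Our purpose is to settle both questions.

\subsection{Main result}
For $s\ge0$ and $z\in\C^k$, define
\[
 q_s(z)=\sum_{j=1}^k\frac{|z_j|^2}{2/b_j+s^2},\qquad
 \Theta_s=|\{q_s<1\}|=\frac{\pi^k}{k!}\prod_{j=1}^k\Bigl(\frac2{b_j}+s^2\Bigr),
\]
and for $T>0$,
\begin{equation}\label{h}
 \begin{gathered}
 h_s(T)=\kappa\int_{\{q_s<T\}}(T-q_s(z))^\beta\,dz=\kappa\,\Theta_s\,S\,T^{k+\beta},\\
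 S=\frac{k!\,\Gamma(\beta+1)}{\Gamma(k+\beta+1)} .
 \end{gathered}
\end{equation}
For $m\ge1$, let $v(E)$ be the volume of the ball in $\R^m$ on which the principal
Dirichlet eigenvalue of $-\Delta/2$ equals $E$. Thus $v(E)=v(1)E^{-m/2}$, and
$v(1)=\pi/\sqrt2$ if $m=1$. For $m=0$, we regard $\R^m$ as a single point of unit
mass and put $v(E)=1$.

\begin{thm}\label{main}
Under assumptions {\upshape(i)} and {\upshape(ii)}, for all $k\ge1$ and $m\ge0$,
\begin{equation}
 \log N(E_0+E)\sim-h_\sigma(|\log E|)\,v(E)\quad\text{as }E\downarrow0.
\end{equation}
In particular, \eqref{LW} holds for Poissonian impurities in three dimensions.
\end{thm}

The formula can be read as follows. Let $E=e^{-T}$, and consider a state which is the
Gaussian ground state in $z$ and is spread over a region $Y$ in $y$. The kinetic
energy in $y$ forces $|Y|\ge v(E)$. An impurity of mass $M$ at the position $z$ is
felt with the weight $Me^{-q_\sigma(z)}$. Hence each unit cell over $Y$ with
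$q_\sigma(z)<T$ should carry a mass below $e^{-(T-q_\sigma(z))}$. By \eqref{mass},
the total cost of this is $h_\sigma(T)|Y|$. The theorem asserts that no other
configuration is cheaper to leading order.

The proof adapts the scheme by which Fukushima and Ueki \cite{FU11} reduced the
moments of the parabolic Anderson problem on a perturbed lattice to an optimal
configuration. That scheme builds on \cite{Fuk09} and on Sznitman's method of
enlargement of obstacles \cite{Szn98}, a version of which was also used in
\cite{Erd98}. One singles out \emph{density boxes}, shows by a \emph{spectral
control} that they act as traps, and checks that the entropy of the remaining boxes
is negligible compared with their cost.

The new point is the spectral control. A state in the lowest Landau level may have
zeros of high order at the impurities, so a box containing an impurity need not
repel it. We therefore define density boxes through the cost of their surroundings.
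We then show that any such state of low energy forces the full cost $h_\sigma(T)$
around the places where it lives. For this we use the level set argument of Talenti
\cite{Tal76}, in the form introduced for the Fock space by Nicola and Tilli
\cite{NT22}. Neither Theorem~\ref{erdos} nor \cite{Erd96} is used.

\section{Proof of Theorem \ref{main}}
Write $\frac12(-i\nabla-A)^2=H_\perp-\frac12\Delta_y$. The lowest eigenvalue of
$H_\perp$ in $L^2(\C^k)$ is $E_0$, with the eigenspace
\[
 \LL=\bigl\{\phi=Fe^{-q_0/2}\in L^2(\C^k):F\text{ is entire}\bigr\},
\]
and the rest of its spectrum lies in $[E_0+b_*,\infty)$, where $b_*=\min_jb_j$. Let
$P_0$ be the orthogonal projection onto $\LL$, acting in the variable $z$. For
compactly supported $\psi\in H^1(\R^d)$, the quadratic form $\en$ of $H-E_0$
satisfies
\begin{equation}\label{form}
 \en(\psi)\ge\int_{\R^d}\Bigl(\frac12|\nabla_y\psi|^2+b_*|(1-P_0)\psi|^2
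 +V|\psi|^2\Bigr)dx .
\end{equation}
The symbol $\|\cdot\|$ denotes the $L^2$ norm, and $B_t$ is the ball of radius $t$ in
$\C^k$ centered at the origin.

\subsection{Method of enlargement of obstacles}\label{MEO}
Fix $\e\in(0,1/2)$ and put $\rho=1/(1+\e)$. Let $s=0$ if $\sigma=0$, and fix
$s\in(0,\sigma)$ otherwise. We shall choose two large integers $n$ and $r$, in this
order, and then let a parameter $T$ tend to infinity. The positive constants $c,C$
may depend on the model and on $\e,s,n,r$, but not on $T$ or on the realization
of $\mu$.

Put $\alpha_0=0$ and $\alpha_l=(l/n)^\beta$ for $1\le l\le n$. The sums
\begin{equation}\label{Sn}
 S_n=\sum_{l=1}^{n-2}(\alpha_l-\alpha_{l-1})\Bigl(1-\frac{l+1}{n}\Bigr)^k
\end{equation}
converge as $n\to\infty$ to $\int_0^1(1-t)^k\beta t^{\beta-1}dt$ if $\beta>0$, and to
$1$ if $\beta=0$. In both cases the limit is $S$. We fix $n\ge3$ with $S_n>\rho S$.

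We tile $\C^k$ by the cubes $Q=r(p+[0,1)^{2k})$, $p\in\Z^{2k}$, and $\R^m$ by the
analogous cubes $D$. If $m=0$, there is only one $D$. We call $Q\times D$ a
\emph{box} and $\C^k\times D$ a \emph{slab}. Let $l(Q,D)$ be the largest
$l\in\{1,\dots,n\}$ such that
\[
 \mu(Q\times D)\le e^{-lT/n},
\]
and let $l(Q,D)=0$ if there is none. Put
$R=(3T\e^{-1}\max_j(2/b_j+s^2))^{1/2}$, so that
\begin{equation}\label{R}
 \e q_s(z)\ge3T\quad\text{for }|z|\ge R .
\end{equation}
Let $\nb(Q)$ be the family of cubes at distance at most $2R$ from $Q$. For large $T$,
\begin{equation}\label{count}
 \#\nb(Q)\le C_1T^kr^{-2k},
\end{equation}
where $C_1$ does not depend on $r$.

\begin{Def}
A box $Q\times D$ is called \emph{rare} if
\begin{equation}\label{rare}
 \kappa T^\beta r^{2k}\sum_{Q'\in\nb(Q)}\alpha_{l(Q',D)}\ge\rho^{k+1}h_s(T),
\end{equation}
and a \emph{density box} otherwise. The union of the density boxes is denoted by
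$\den$, and its complement by $\rare$.
\end{Def}

Whether a box is rare depends only on the restriction of $\mu$ to its slab. The next
statement, proved in Subsection~\ref{control}, says that a state with energy well
below $e^{-T}$ has almost no mass on $\den$.

\begin{spec}
For all large $T$, every realization of $\mu$ with locally bounded $V$, and every
compactly supported $\psi\in H^1(\R^d)$,
\begin{equation}\label{spec}
 \int_{\den}|\psi|^2dx\le CT^k\bigl(e^{T}\en(\psi)+e^{-T}\|\psi\|^2\bigr).
\end{equation}
\end{spec}

On the other hand, a rare box is expensive.

\begin{lem}\label{cost}
If $r$ is large enough, then for all large $T$,
\[
 \P(Q\times D\text{ is rare})\le\exp\bigl(-\rho^{k+3}r^mh_s(T)\bigr).
\]
\end{lem}

\begin{proof}
A box consists of $r^d$ unit cells. Hence \eqref{mass} gives, for $1\le l\le n$ and
large $T$,
\[
 \P(l(Q',D)=l)\le\P(M_0\le e^{-lT/n})^{r^d}\le\exp(-\rho\kappa T^\beta r^d\alpha_l).
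\]
This bound is trivially true for $l=0$. By independence, each particular profile
$(l(Q',D))_{Q'\in\nb(Q)}$ satisfying \eqref{rare} has probability at most
$\exp(-\rho^{k+2}r^mh_s(T))$. By \eqref{count}, the number of profiles is at most
\[
 \exp\bigl(C_1T^kr^{-2k}\log(n+1)\bigr).
\]
Since $h_s(T)\ge h_s(1)T^k$ for $T\ge1$, this factor is at most
$\exp((\rho^{k+2}-\rho^{k+3})h_s(T))$ when $r$ is large.
\end{proof}

We fix $r$ as in this lemma. If $m\ge1$, we also take $r$ so large that
\begin{equation}\label{r-choice}
 (\rho^{k+3}-\rho^{k+4})\,r^mh_s(1)\ge3k .
\end{equation}

\subsection{Proof of the spectral control}\label{control}
Let $g_s(z)=(\pi s^2)^{-k}e^{-|z|^2/s^2}$ if $s>0$, and let $g_0=\delta_0$. By
assumption (i) and the choice of $s$, there is $a\in(0,1)$ such that
\begin{equation}\label{minorant}
 u(z,y)\ge c\,(1_{B_{2a}}*g_s)(z)\quad\text{for }z\in\C^k,\ |y|\le a .
\end{equation}
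Let $\chi$ be a smooth radial probability density which is supported in $B_a$ and
nonincreasing in $|z|$. For $\phi\in\LL\setminus\{0\}$, we put
\[
 f=g_s*|\phi|^2,\qquad w=\chi*\log f .
\]

\begin{lem}\label{psh}
The function $\log f+q_s$ is plurisubharmonic, $w$ is smooth, and
\begin{equation}\label{compare}
 |\phi|^2\le Cf,\qquad f\le Ce^{w},\qquad e^{w}\le\chi*f ,
\end{equation}
with $C$ independent of $\phi$.
\end{lem}

\begin{proof}
Write $\phi=Fe^{-q_0/2}$. If $s=0$, then $\log f+q_0=\log|F|^2$ is plurisubharmonic.
If $s>0$, completing the square gives
\[
 f(z)e^{q_s(z)}=(\pi s^2)^{-k}\int_{\C^k}|F(\zeta+\theta z)|^2
 \exp\Bigl(-\sum_j\Bigl(\frac{b_j}2+\frac1{s^2}\Bigr)|\zeta_j|^2\Bigr)d\zeta,
\]
where $(\theta z)_j=2z_j/(2+b_js^2)$. This is the squared norm of a holomorphic map
into a Hilbert space, so its logarithm is plurisubharmonic. In particular, $\log f$
is locally integrable and $w$ is smooth.

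The function $\chi*q_s-q_s$ is constant. Therefore the sub-mean value inequality for
$\log f+q_s$ gives $w\ge\log f-C$. The third bound in \eqref{compare} is Jensen's
inequality. The first is trivial if $s=0$. If $s>0$, then
$f\ge c\,\chi*|\phi|^2\ge c|\phi|^2$, by the second and third bounds for $s=0$.
\end{proof}

The following lemma is the main step.

\begin{lem}\label{key}
The following holds for all large $T$, uniformly in $\phi\in\LL\setminus\{0\}$ and
$\mu$. Suppose that $z_0\in Q$ and that every $Q'\in\nb(Q)$ satisfies
\begin{gather}
 \sup_{Q'}w\le w(z_0)+T,\label{A}\\
 (1\wedge\mu(Q'\times D))\inf_{Q'}e^{w}\le e^{w(z_0)-T}.\label{B}
\end{gather}
Then $Q\times D$ is rare.
\end{lem}

\begin{proof}
Multiplying $\phi$ by a constant, we may assume $w(z_0)=0$. We also move the origin
to $z_0$. This changes $q_s$ by an affine function, so $\log f+q_s$ is
plurisubharmonic in the new coordinates as well. By \eqref{A}, we have $w\le T$ on
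$B_{2R}$.

We first show that
\begin{equation}\label{level}
 |\{z\in B_R:w(z)>-t\}|\ge\rho^k\Theta_st^k\quad\text{for }0<t\le T .
\end{equation}
Put $\tilde w=w-\e q_s$ and $G_t=\{z\in B_R:\tilde w(z)>-t\}$. This open set contains
the origin. Its closure lies inside $B_R$, because $\tilde w\le-2T$ on $\partial B_R$
by \eqref{R}. Pass to the coordinates $\zeta_j=(2/b_j+s^2)^{-1/2}z_j$, in which
$q_s=|\zeta|^2$, and let $G(t)$ be the volume of $G_t$ in these coordinates. Since
$w+q_s$ is plurisubharmonic, we have $\Delta_\zeta\tilde w\ge-4k/\rho$. By Sard's
theorem, the divergence theorem and the coarea formula, for almost every $t$,
\[
 \int_{\partial G_t}|\nabla\tilde w|=-\int_{G_t}\Delta\tilde w\le\frac{4k}{\rho}G(t),
 \qquad \int_{\partial G_t}\frac1{|\nabla\tilde w|}\le G'(t).
\]
The isoperimetric inequality in $\R^{2k}$ and the Cauchy--Schwarz inequality now give
\[
 4k^2\Bigl(\frac{\pi^k}{k!}\Bigr)^{1/k}G(t)^{2-1/k}\le|\partial G_t|^2
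 \le\frac{4k}{\rho}G(t)G'(t).
\]
Thus $(G^{1/k})'\ge\rho(\pi^k/k!)^{1/k}$ almost everywhere. As $G$ is nondecreasing,
we get $G(t)\ge\rho^k\pi^kt^k/k!$. Returning to the variable $z$ and using
$w\ge\tilde w$, we obtain \eqref{level}.

We next show that $w$ varies little on most cubes. The function $U=\log f+q_s$ is
subharmonic, and $U\le CR^2$ on $B_{2R}$ by \eqref{compare}. The averages of $U$ over
centered balls increase with the radius, and $\chi$ is a mixture of uniform
distributions on centered balls of radius at most $a$. Hence the average of $U$ over
$B_{2R}$ is at least $(\chi*U)(0)\ge w(0)=0$. It follows that
$\int_{B_{2R}}|U|\le CR^{2k+2}$.

Every subharmonic function on $B_{2R}$ satisfies
\[
 \int_{B_{3R/2}}|\nabla U|\le\frac CR\int_{B_{2R}}|U| .
\]
Indeed, by scaling it suffices to take $R=1$. The positive measure $\Delta U$ has
mass at most $C\int_{B_2}|U|$ on $B_{7/4}$, and in that ball $U$ is the Newtonian
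potential of this measure plus a harmonic function. Both terms obey the bound.

Consequently $\int_{B_{3R/2}}|\nabla\log f|\le CR^{2k+1}$. Since
$\nabla w=\chi*\nabla\log f$, we have
\[
 \sup_{Q'}w-\inf_{Q'}w\le C\int_{Q'+B_a}|\nabla\log f| .
\]
The sum of these oscillations over the cubes meeting $B_R$ is therefore at most
$CT^{k+1/2}$. In particular, the oscillation exceeds $T/n$ on at most $CT^{k-1/2}$ of
these cubes.

Finally, let $1\le l\le n-2$. Suppose that $Q'$ meets the set in \eqref{level} with
$t=(1-(l+1)/n)T$, and that the oscillation of $w$ on $Q'$ is at most $T/n$. Then
$Q'\in\nb(Q)$ and $\inf_{Q'}w\ge-T+lT/n$. By \eqref{B}, we get
$\mu(Q'\times D)\le e^{-lT/n}$, that is, $l(Q',D)\ge l$. Hence
\[
 r^{2k}\,\#\{Q'\in\nb(Q):l(Q',D)\ge l\}
 \ge\rho^k\Theta_sT^k\Bigl(1-\frac{l+1}n\Bigr)^k-CT^{k-1/2}.
\]
Multiplying by $\alpha_l-\alpha_{l-1}\ge0$ and summing over $l$, we find
\[
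 r^{2k}\sum_{Q'\in\nb(Q)}\alpha_{l(Q',D)}\ge\rho^k\Theta_sS_nT^k-CT^{k-1/2}.
\]
Since $S_n>\rho S$, this implies \eqref{rare} for large $T$.
\end{proof}

Let $\tilde\mu\le\mu$ be obtained by dividing the restriction of $\mu$ to each box
$Q\times D$ by $1\vee\mu(Q\times D)$. For each $D$, let $\den_D$ be the union of the
cubes $Q$ for which $Q\times D$ is a density box, and put
\[
 W_D(z)=\int_{\C^k\times D}(\chi*g_s)(z-z')\,\tilde\mu(dz',dy').
\]

\begin{lem}\label{landau}
For all large $T$ and all $\phi\in\LL$,
\[
 \int_{\den_D}|\phi|^2dz\le CT^k\Bigl(e^T\int_{\C^k}W_D|\phi|^2dz+e^{-T}\|\phi\|^2\Bigr).
\]
\end{lem}

\begin{proof}
We may assume $\phi\ne0$. If $z_0\in Q\subset\den_D$, then \eqref{A} or \eqref{B}
fails for some $Q'$, by Lemma~\ref{key}. Therefore
\[
 e^{w(z_0)}\le\sum_{Q'\in\nb(Q)}\Bigl(e^{-T}\sup_{Q'}e^w
 +e^T\tilde\mu(Q'\times D)\inf_{Q'}e^w\Bigr).
\]
We integrate this over $z_0\in\den_D$. By \eqref{count}, each $Q'$ receives a weight
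at most $CT^k$. By \eqref{compare}, we have $|\phi|^2\le Ce^w$ and
\begin{gather*}
 \sum_{Q'}\sup_{Q'}e^w\le C\sum_{Q'}\int_{Q'+B_a}f\le C\|\phi\|^2,\\
 \sum_{Q'}\tilde\mu(Q'\times D)\inf_{Q'}e^w
 \le\int_{\C^k\times D}(\chi*f)(z')\,\tilde\mu(dz',dy')=\int_{\C^k}W_D|\phi|^2dz .
\end{gather*}
This proves the lemma.
\end{proof}

\begin{proof}[Proof of the spectral control]
Let $\en_D$ be the integral in \eqref{form} restricted to the slab $\C^k\times D$, so
that $\sum_D\en_D\le\en(\psi)$. Define $\phi_D\in\LL$ by
\[
 \phi_D=r^{-m}\int_DP_0\psi(\cdot,y)\,dy .
\]
We write $\psi-\phi_D=(1-P_0)\psi+(P_0\psi-\phi_D)$ and apply the Poincar\'e
inequality on $D$ to the second term. This gives
\begin{equation}\label{close}
 \int_{\C^k\times D}|\psi-\phi_D|^2dx\le C\en_D .
\end{equation}
For $y\in D$, put
\[
 W(z,y)=\int_{\C^k\times D}(\chi*g_s)(z-z')\,1_{\{|y-y'|\le a\}}\,\tilde\mu(dz',dy').
\]
We have $W\le CV$ by \eqref{minorant}, and $W\le C$ because $\tilde\mu$ gives mass at
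most one to each box. Moreover $W_D(z)\le C\int_DW(z,y)\,dy$. Together with
\eqref{close}, these bounds yield
\[
 \int_{\C^k}W_D|\phi_D|^2dz
 \le C\int_{\C^k\times D}\bigl(W|\psi|^2+W|\psi-\phi_D|^2\bigr)dx\le C\en_D .
\]
Using \eqref{close} once more and then Lemma~\ref{landau}, we obtain
\begin{align*}
 \int_{\den_D\times D}|\psi|^2dx&\le2r^m\int_{\den_D}|\phi_D|^2dz+C\en_D\\
 &\le CT^k\bigl(e^T\en_D+e^{-T}\|\phi_D\|^2\bigr).
\end{align*}
Since $\sum_Dr^m\|\phi_D\|^2\le\|\psi\|^2$, summation over $D$ gives \eqref{spec}.
\end{proof}

\subsection{Proof of the upper bound}\label{upper}
We now put $T=(1-\e)|\log E|$. By the spectral control,
\begin{equation}\label{small}
 \int_{\den}|\psi|^2dx\le\eta:=CT^kE^{\e}
 \quad\text{if }\|\psi\|=1\text{ and }\en(\psi)\le2E,
\end{equation}
and $\eta\to0$ as $E\downarrow0$.

The diamagnetic inequality (see \cite{AHS78}) bounds the modulus of the Dirichlet
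heat kernel of $H$ in any cube by the free heat kernel. Hence the orthonormal
Dirichlet eigenfunctions $\psi_i$, with eigenvalues $\lambda_i$, satisfy
\begin{equation}\label{dia}
 \sum_{i:\lambda_i\le\lambda}|\psi_i(x)|^2\le(2\pi)^{-d/2}e^{\lambda}
 \quad\text{for almost every }x .
\end{equation}

Assume first that $m=0$. For small $E$, each $\psi_i$ with $\lambda_i\le E_0+E$ has at
least half of its mass in $\rare$, by \eqref{small}. Then \eqref{dia} gives
$n_L(E_0+E)\le C|\rare\cap\Lambda_L|$. Taking the expectation and using
Lemma~\ref{cost}, we get
\begin{equation}\label{up0}
 N(E_0+E)\le C\exp\bigl(-\rho^{k+3}h_s(T)\bigr).
\end{equation}

Assume next that $m\ge1$. Let $K\ge1$, and let $L_E$ be the smallest multiple of $2r$
exceeding $KE^{-1/2}$. Choose smooth real functions $\xi_p$, $p\in\Z^d$, supported in
$pL_E/2+\Lambda_{L_E}$, such that $\sum_p\xi_p^2=1$ and
$\sum_p|\nabla\xi_p|^2\le C_2L_E^{-2}$, where $C_2$ depends only on $d$. We fix $K$ so
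that $C_2K^{-2}\le\e$. The map $\psi\mapsto(\xi_p\psi)_p$ is an isometry, and the IMS
localization formula gives
\[
 \sum_p\en(\xi_p\psi)=\en(\psi)+\frac12\sum_p\|\psi\nabla\xi_p\|^2
 \le\en(\psi)+\e E\|\psi\|^2 .
\]
By the min-max principle, $n_L(E_0+E)$ is at most the total number of Dirichlet
eigenvalues not exceeding $E_0+(1+\e)E$ in those cubes $pL_E/2+\Lambda_{L_E}$ which
meet $\Lambda_L$. Each cube has at most $CL_E^d$ of them by \eqref{dia}. Letting
$L\to\infty$, we obtain
\begin{equation}\label{finite}
 N(E_0+E)\le C\,\P\bigl(n_{L_E}(E_0+(1+\e)E)\ge1\bigr).
\end{equation}

Let $Y$ be the union of the cubes $D\subset[0,L_E)^m$ for which some box
$Q\times D\subset[0,L_E)^d$ is rare. We claim that the event in \eqref{finite} implies
\begin{equation}\label{Y}
 |Y|\ge v((1+2\e)E)
\end{equation}
for small $E$. On this event, let $\psi$ be a normalized ground state in
$\Lambda_{L_E}$, and put $\Psi(y)=\|\psi(\cdot,y)\|_{L^2(\C^k)}$. Then
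$\Psi\in H^1_0((0,L_E)^m)$ and $\|\Psi\|=1$. By \eqref{form} and \eqref{small},
\[
 \frac12\|\nabla\Psi\|^2\le\frac12\|\nabla_y\psi\|^2\le(1+\e)E,\qquad
 \int_{Y^c}\Psi^2dy\le\eta .
\]
The function $(\Psi-\eta^{1/4}L_E^{-m/2})_+$ has norm at least $1-\eta^{1/4}$. By
Chebyshev's inequality, it vanishes outside a set of volume at most
$|Y|+\eta^{1/2}L_E^m$. Hence the Faber--Krahn inequality in $\R^m$ gives
\[
 |Y|+\eta^{1/2}L_E^m\ge v\bigl((1-\eta^{1/4})^{-2}(1+\e)E\bigr).
\]
Since $L_E^m\le Cv(E)$ and $\eta\to0$, the claim follows.

The events $\{D\subset Y\}$ depend on disjoint slabs, so they are independent. For
small $E$ we have $L_E^{2k}\le e^{3kT}$. By Lemma~\ref{cost} and \eqref{r-choice},
\[
 \P(D\subset Y)\le L_E^{2k}\exp\bigl(-\rho^{k+3}r^mh_s(T)\bigr)
 \le\exp\bigl(-\rho^{k+4}r^mh_s(T)\bigr).
\]
There are at most $2^{L_E^m}$ possible sets $Y$, and each of them consists of
$|Y|r^{-m}$ cubes. Therefore \eqref{finite} and \eqref{Y} imply
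\begin{equation}\label{up1}
 \log N(E_0+E)\le Cv(E)-\rho^{k+4}h_s(T)\,v((1+2\e)E).
\end{equation}
The first term is negligible because $h_s(T)\to\infty$.

We divide the logarithm of \eqref{up0}, or \eqref{up1}, by $h_\sigma(|\log E|)v(E)$
and let $E\downarrow0$. Letting then $\e\downarrow0$ and $s\to\sigma$, we obtain the
upper bound in Theorem~\ref{main}.

\subsection{Proof of the lower bound}\label{lower}
This part is the usual trial function argument; compare \cite{BHKL95,Erd98,LW04}. In
this subsection we take $T=|\log E|$, $\e\in(0,1/2)$ and $s>\sigma$.

If $m\ge1$, let $Y\subset\R^m$ be the centered ball of volume $v((1-\e)E)$, and let
$\vartheta$ be its normalized Dirichlet ground state. If $m=0$, let $Y=\R^0$ and
$\vartheta=1$. Put
\[
 \xi(z)=1\wedge((1+\e)T-q_0(z))_+,\qquad
 \psi(z,y)=Z^{-1}\xi(z)e^{-q_0(z)/2}\vartheta(y),
\]
where the normalizing constant $Z$ has a positive limit as $E\downarrow0$. Since
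$e^{-q_0/2}\in\LL$, the ground state representation gives
\begin{equation}\label{kin}
 \begin{split}
 \en(\psi)-\int V|\psi|^2dx
 &\le(1-\e)E+\frac1{2Z^2}\int_{\C^k}|\nabla\xi|^2e^{-q_0}dz\\
 &\le(1-\e)E+CT^kE^{1+\e}.
 \end{split}
\end{equation}

Write $\gamma=(\gamma',\gamma'')\in\Z^{2k}\times\Z^m$. By \eqref{decay}, we have
$u(x-x')\le Ce^{-|x-\gamma|^2/s^2}$ for all $x'\in\gamma+[0,1)^d$. Computing the
Gaussian integral in $z$, we find
\begin{equation}\label{pot}
 \int V|\psi|^2dx\le CX,\qquad
 X:=\sum_{\gamma}M_\gamma e^{-q_s(\gamma')}p(\gamma''),
\end{equation}
where $p(\gamma'')=\int\vartheta(y)^2e^{-|y-\gamma''|^2/s^2}dy$. The sum of
$p(\gamma'')$ over all $\gamma''$ is at most $C$. Its sum over
$\dist(\gamma'',Y)>T$ is at most $Ce^{-cT^2}$. Define
\begin{gather*}
 J=\{\gamma:q_s(\gamma')<(1+\e)T,\ \dist(\gamma'',Y)\le T\},\\
 \Xi=\bigl\{M_\gamma\le e^{q_s(\gamma')-(1+2\e)T}\text{ for all }\gamma\in J\bigr\}.
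\end{gather*}
All exponents in the definition of $\Xi$ are below $-\e T$, so \eqref{mass} applies
to them uniformly. Comparing the sum over $\gamma'$ with the integral in \eqref{h},
and using $T=o(E^{-1/2})$, we get
\begin{equation}\label{Xi}
 \log\P(\Xi)\ge-(1+o(1))\,h_s((1+2\e)T)\,v((1-\e)E).
\end{equation}
On $\Xi$, the terms of $X$ with $\gamma\in J$ add up to at most $CT^kE^{1+2\e}$. The
sum of the other terms is independent of $\Xi$, and its mean is at most
$CT^kE^{1+\e}$. By Markov's inequality,
\begin{equation}\label{X}
 \P(X\le E^{1+\e/2})\ge\tfrac12\P(\Xi)
\end{equation}
for small $E$. On this event, \eqref{kin} and \eqref{pot} give $\en(\psi)\le E$.

The support of $\psi$ lies in a lattice translate of $\Lambda_L$, with
$L\le C\sqrt T$ if $m=0$ and $L\le CE^{-1/2}$ if $m\ge1$. By \eqref{ids},
\[
 N(E_0+E)\ge\tfrac12L^{-d}\,\P(\Xi).
\]
In both cases $\log L=o(h_\sigma(T)v(E))$. Using \eqref{Xi} and letting
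$\e\downarrow0$ and $s\downarrow\sigma$, we obtain the lower bound. This completes the
proof of Theorem~\ref{main}. \qed

\begin{rem}
For the Poisson point process, Theorem~\ref{main} with $\sigma=0$ also holds for hard
obstacles, that is, when $u=\infty$ on a ball centered at the origin and $u=0$
elsewhere. The upper bound follows by monotonicity in $u$. For the lower bound, we
use the same $\psi$ and require all cells within a fixed distance of its support to
be empty.
\end{rem}

\section{Higher Landau levels and the heat kernel}\label{further}

\subsection{Asymptotics at each Landau level}
Let $d=2$. The eigenvalues of $H_\perp$ are the Landau levels $E_p=b(p+1/2)$,
$p\ge0$. We denote the corresponding projections by $P_p$ and put
$P_{<p}=\sum_{j<p}P_j$. As in \cite{KR06,Klo10}, we assume that
\begin{equation}\label{gap}
 V\le v_+<b\quad\text{almost surely}
\end{equation}
for a constant $v_+>0$, so that there is a spectral gap below each $E_p$.

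Consider bounded random operators which are covariant under the magnetic
translations by $r\Z^2$. For a nonnegative operator $G$ of this kind, the trace per
unit area is
\[
 \tau(G)=r^{-2}\,\E[\Tr(1_QG1_Q)],\qquad Q=[0,r)^2 .
\]
If $G$ is covariant under $\Z^2$, this does not depend on $r$. The measure
$\varrho(I)=\tau(1_I(H))$ is the density of states measure, and its distribution
function agrees with $N$ at the points of continuity; see \cite{HLMW01}.

\begin{thm}\label{higher}
Let $d=2$, and assume {\upshape(i)}, {\upshape(ii)} and \eqref{gap}. Then for every
$p\ge0$, as $E\downarrow0$,
\[
 \log\varrho([E_p,E_p+E])\sim-h_\sigma(|\log E|)
 =-\frac{\kappa\pi}{\beta+1}\Bigl(\frac2b+\sigma^2\Bigr)|\log E|^{\beta+1}.
\]
\end{thm}

In particular, for compactly supported $u$ and couplings with
$\P(M_0\le t)=t^{\kappa+o(1)}$, the right hand side is $-(\kappa\pi/b)|\log E|^2$.

\begin{proof}
Stationarity gives $\tau(G^*G)=\tau(GG^*)$ for every covariant $G$. For covariant
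projections $\Pi$ and $\Pi'$, the polar decomposition of $\Pi'\Pi$ then shows that
\begin{equation}\label{dim}
 \tau(\Pi)\le\tau(\Pi')\quad\text{if }\Ran\Pi\cap\Ker\Pi'=\{0\}\text{ almost surely}.
\end{equation}
Let $\Pi_t\le P_p$ be the spectral projection for $[0,t]$ of the operator $P_pVP_p$
on $\Ran P_p$. We first reduce the problem to this operator, as is done in
\cite{KR06}, by showing that
\begin{equation}\label{toeplitz}
 \tau(\Pi_{(1-v_+/b)E})\le\varrho([E_p,E_p+E])\le\tau(\Pi_{2E})
 \quad\text{for }0<E<b-v_+ .
\end{equation}
For $\psi$ in the form domain, write $\psi=\psi_-+\psi_0+\psi_+$ with
$\psi_-=P_{<p}\psi$ and $\psi_0=P_p\psi$. If $\psi\ne0$ belongs to
$\Ker(P_{<p}+\Pi_{2E})$, then
\[
 \langle\psi,(H-E_p)\psi\rangle\ge(b-v_+)\|\psi_+\|^2
 +\tfrac12\langle\psi_0,V\psi_0\rangle>E\|\psi\|^2 .
\]
If instead $\psi$ belongs to $\Ran(P_{<p}+\Pi_{(1-v_+/b)E})$, then
\[
 \langle\psi,(H-E_p)\psi\rangle\le-b\|\psi_-\|^2
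 +\frac b{v_+}\langle\psi_-,V\psi_-\rangle
 +\frac{\langle\psi_0,V\psi_0\rangle}{1-v_+/b}\le E\|\psi\|^2 .
\]
By \eqref{dim}, the number $\varrho((-\infty,E_p+E])-\tau(P_{<p})$ lies between the
two bounds in \eqref{toeplitz}. Moreover, in the sense of forms, $H<E_p$ on
$\Ran P_{<p}$ and $H\ge E_p$ on $\Ker P_{<p}$. Hence \eqref{dim} also gives
$\varrho((-\infty,E_p))=\tau(P_{<p})<\infty$, and \eqref{toeplitz} follows. It
remains to prove that $\log\tau(\Pi_E)\sim-h_\sigma(|\log E|)$.

For the upper bound, we use the parameters of Subsections~\ref{MEO} and \ref{upper}.
A constant multiple $\mathcal U$ of $(2\partial_{\bar z}+bz/2)^p$ maps $\Ran P_p$
unitarily onto $\LL$ and commutes with the magnetic translations. Each
$\psi\in\Ran P_p$ solves the elliptic equation $H_\perp\psi=E_p\psi$. Interior
estimates therefore give
$\sup_{B_a}|\mathcal U\psi|^2\le C\int_{B_{2a}}|\psi|^2$. By magnetic translations,
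we get $\chi*|\mathcal U\psi|^2\le C\,1_{B_{2a}}*|\psi|^2$ everywhere. Together with
\eqref{minorant}, this implies
\[
 \int W_D|\mathcal U\psi|^2dz\le C\langle\psi,V\psi\rangle\le CE\|\psi\|^2
 \quad\text{for }\psi\in\Ran\Pi_E .
\]
By Lemma~\ref{landau}, for small $E$, every function in the range of
$\tilde\Pi=\mathcal U\Pi_E\mathcal U^*$ has at least half of its mass in $\rare$. In
other words, $\tilde\Pi\le2\tilde\Pi1_\rare\tilde\Pi$. Since $\tilde\Pi\le P_0$ and
the kernel of $P_0$ equals $b/(2\pi)$ on the diagonal,
\[
 \tau(\Pi_E)=\tau(\tilde\Pi)\le2\tau(1_\rare\tilde\Pi1_\rare)
 \le2\tau(1_\rare P_01_\rare)=\frac b\pi\,\P(Q\text{ is rare}).
\]
Lemma~\ref{cost} now gives the upper bound.

For the lower bound, we use the notation of Subsection~\ref{lower}. Let
$K_x=P_p(\cdot,x)$ be the kernel of $P_p$. Then $\|K_x\|^2=b/(2\pi)$, and
$|K_x(z)|^2$ is a polynomial in $|z-x|^2$ times $e^{-q_0(z-x)}$. Since $s>\sigma$, the
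computation leading to \eqref{pot} gives $\langle K_x,VK_x\rangle\le CX$ for all
$x\in[0,1)^2$. On the event in \eqref{X}, we thus have
\[
 \|\Pi_EK_x\|^2\ge\|K_x\|^2-E^{-1}\langle K_x,VK_x\rangle\ge\frac b{4\pi}
\]
for small $E$. Therefore
\[
 \tau(\Pi_E)=\E\Bigl[\int_{[0,1)^2}\|\Pi_EK_x\|^2dx\Bigr]\ge\frac b{8\pi}\P(\Xi),
\]
and \eqref{Xi} completes the proof.
\end{proof}

\subsection{The averaged heat kernel}
The Laplace transform of $N$ is the expected trace per unit volume of $e^{-tH}$.
Without a field, its logarithm is of order $-t^{3/5}$ in three dimensions
\cite{DV75}. Theorem~\ref{main} gives the corresponding statement in a magnetic field.

\begin{prop}
Let $d=3$, let $\mu$ be the Poisson point process of intensity $\nu$, and assume
{\upshape(i)}. Then, as $t\to\infty$,
\[
 \log\int e^{-t(\lambda-E_0)}dN(\lambda)\sim
 -\Bigl(\frac32\pi^4\nu^2\Bigl(\frac2b+\sigma^2\Bigr)^2\Bigr)^{1/3}
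 t^{1/3}(\log t)^{2/3}.
\]
\end{prop}

\begin{proof}
Let $c_*=\nu\pi^2(2/b+\sigma^2)/\sqrt2$ and $I(E)=c_*E^{-1/2}|\log E|$. Given $\e>0$,
choose $E_1\in(0,1)$ such that $-\log N(E_0+E)/I(E)$ lies in $[1-\e,1+\e]$ for
$0<E\le E_1$. The infimum of $tE+I(E)$ over $(0,E_1]$ is attained at
$E=t^{-2/3+o(1)}$, and it is asymptotic to $(3c_*^2t)^{1/3}(\log t)^{2/3}$.

The Laplace transform equals $t\int_0^\infty e^{-tE}N(E_0+E)\,dE$. It is at least
$e^{-tE}N(E_0+E)$ for each $E>0$, which gives the lower bound. The part of the
integral with $E\le E_1$ is at most
\[
 t\exp\Bigl(-(1-\e)\inf_{0<E\le E_1}(tE+I(E))\Bigr).
\]
The remaining part is $O(e^{-tE_1})$, since $N(\lambda)\le e^\lambda$ by \eqref{dia}.
Letting $\e\downarrow0$ proves the proposition.
\end{proof}

\end{document}
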